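# ACCELERATED CONVERGENCE OF FLOATING-POINT CONJUGATE GRADIENTS USING DISCRETE MECHANICS

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

This work determines how much precision the conjugate gradient method needs in order to keep its square-root rate of convergence. Let $\kappa$ be the condition number, $\varepsilon$ the relative error of the basic operations, and $\tau$ the tolerance. Suppose that $\delta=\varepsilon\kappa\log(1/\tau)$ is below an absolute constant. Then the standard iteration, without restarts or reorthogonalization, reduces the energy norm of its updated residual by the factor $\tau$ within
$$1+\big(1+O(\sqrt\delta)\big)\tfrac12\sqrt\kappa\,\log(3/\tau)$$
steps. The relative error of the computed solution is then at most $\tau+O(\delta)$. The classical route to such a bound, due to Paige and Greenbaum, requires $\varepsilon\kappa^{9/4}$ to be small. The new condition is optimal up to a constant factor in the standard model of floating-point arithmetic. The proof treats the error of the iteration as a dissipative mechanical system, obtained from the discrete Lagrange-d'Alembert principle, on which rounding errors act as external forces.

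## 1 INTRODUCTION

The behavior of the conjugate gradient (CG) method under rounding has been studied since Hestenes and Stiefel introduced the method [1]. In exact arithmetic, CG solves a positive definite system $Ax=b$ to relative accuracy $\tau$ in about $\frac12\sqrt\kappa\log(2/\tau)$ steps. The usual proof relies on the mutual orthogonality of all residuals, which rounding destroys. It is therefore natural to ask for which $\kappa$ the square-root rate survives. One cannot expect it beyond $\varepsilon\kappa\approx1$, where the error in a product with $A$ is as large as the smallest eigenvalue. To the author's knowledge, it has remained open whether the rate holds up to that limit.

The closest earlier results are the following; a survey is given in [2]. Woźniakowski [3] and Bollen [4] analyzed descent methods and variants of CG under rounding, with rates of steepest-descent type. Paige [5] proved that after $k$ steps of the floating-point Lanczos process, the Ritz values lie within $O(k^{5/2}\varepsilon\|A\|)$ of the spectral interval of $A$. Greenbaum [6] identified perturbed CG with exact CG for a larger matrix, and obtained the Chebyshev bound for an enlarged interval. The analyses of Druskin, Greenbaum and Knizhnerman [7] and of Musco, Musco and Sidford [8] also rest on Paige's theory.

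Paige's enlarged interval stays away from zero only if $\varepsilon\kappa k^{5/2}\lesssim1$. For $k\approx\sqrt\kappa\log(1/\tau)$, this means
$$\varepsilon\,\kappa^{9/4}\log^{5/2}(1/\tau)\lesssim1 .$$
In double precision, ignoring constants, dimension factors and logarithms, this covers $\kappa$ up to about $10^7$ rather than $10^{16}$. Since $k$ is of order $\sqrt\kappa$, an argument that loses any power of $k$ cannot close the gap.

A related line of work concerns accuracy. Strakoš and Tichý [9] studied the stepwise decrease of the error in finite precision. Greenbaum [10] bounded the attainable accuracy, assuming that the updated residual becomes negligible. Bake, Carson and Ma [11] obtained accuracy bounds without that assumption, after sufficiently many steps.

The formulation used here resembles that of the variational estimators of Izadi [12] and Izadi and Sanyal [13]. There, a Lagrangian is built from residuals, and the Lagrange-d'Alembert principle makes the estimation error move as a damped mechanical system. Stability then follows from a balance law, with no statistical assumptions on the noise. The error of CG can be described in similar terms. Besides its energy balance, the resulting system has a family of conserved quantities. Rounding changes them, in each step, by an amount proportional to the *fraction of the energy dissipated in that step*. The accumulated change is thus governed by the number of digits gained, whatever the number of steps.

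The resulting analysis has four features: (1) it applies to the unmodified iteration, with worst-case rounding errors; (2) it requires only that $\varepsilon\kappa\log(1/\tau)$ be small; (3) it recovers the leading constant $\frac12$ of the exact iteration count; and (4) its precision condition is necessary, up to a constant factor.

Several ideas are borrowed. The conserved quantities are modeled on the generating function for the integrals of the Neumann system and its discretizations [14, 15, 16]. Applying the Chebyshev bound to the tridiagonal matrix generated by the run is Greenbaum's idea [6]. The Riccati argument is a form of the classical pivot test for tridiagonal matrices. The lower bound builds on Powell's planar example for the Fletcher-Reeves method [17].

Section 2 gives the rounding error model, and Section 3 the mechanical formulation. The main result, Theorem 4.1, is proved in Section 4. Section 5 shows that its hypothesis is sharp.

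## 2 THE ITERATION AND ITS ROUNDING ERRORS

### 2.1 Conjugate Gradient Iteration

Let $A\in\mathbb R^{n\times n}$ be symmetric positive definite, with $\kappa=\lambda_{\max}/\lambda_{\min}$. Let $b\neq0$ and $x_*=A^{-1}b$. The Euclidean norm is denoted by $|\cdot|$, and $\|x\|_A^2=x^TAx$. Starting from $x_0=0$, $r_0=b$, $p_{-1}=0$ and $\beta_0=0$, step $k$ of CG computes
$$
\begin{aligned}
&\rho_k=r_k^Tr_k,&&\beta_k=\rho_k/\rho_{k-1}\ \ (k\ge1),&&p_k=r_k+\beta_kp_{k-1},\\
&v_k=Ap_k,&&\sigma_k=p_k^Tv_k,&&\alpha_k=\rho_k/\sigma_k,\\
&x_{k+1}=x_k+\alpha_kp_k,&&r_{k+1}=r_k-\alpha_kv_k .
\end{aligned}\tag{1}
$$
From now on, these symbols denote the *computed* values. Step $k$ is said to be defined if $r_k\ne0$ and $\sigma_k>0$.

### 2.2 Rounding Error Model

**Assumption 2.1.** There is $\varepsilon>0$ such that the operations in (1) satisfy the following bounds.

(a) $|v_k-Ap_k|\le\varepsilon\lambda_{\max}|p_k|$.

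(b) An inner product $X^TY$ has error at most $\varepsilon|X||Y|$.

(c) A quotient has relative error at most $\varepsilon$.

(d) An update $X+\zeta Y$ has error of norm at most $\varepsilon(|X|+|\zeta||Y|)$.

In the *standard model* of floating-point arithmetic, each scalar operation has an arbitrary relative error of size at most the unit roundoff $u$, and there is no underflow or overflow. Let $A$ have at most $\ell$ nonzero entries per row. The usual bounds [18, Chapter 3] then give Assumption 2.1 with
$$\varepsilon=\max\{\gamma_2,\ \gamma_n,\ \sqrt\ell\,\gamma_\ell\},\qquad\gamma_j=ju/(1-ju).$$

Assumption 2.1 is invariant under scaling of $A$. In all proofs, the spectrum of $A$ is therefore taken to lie in $[1,\kappa]$. The letter $C$ and the symbol $O(\cdot)$ involve only absolute constants, which may change from line to line.

## 3 CONJUGATE GRADIENTS AND THE LAGRANGE-D'ALEMBERT PRINCIPLE

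### 3.1 Action Sum Constructed from Residuals

Define a position, a momentum and an energy by
$$e_k=A^{-1}r_k,\qquad y_k=p_k/\rho_k,\qquad f_k=e_k^TAe_k=\|r_k\|_{A^{-1}}^2,$$
with $y_{-1}=0$. Define the weights
$$w_k=\frac1{|r_k|^2},\qquad t_k=\frac1{y_k^TAy_k}.$$
These are exact functions of the computed quantities. Consider the action sum
$$\mathcal S=\sum_k\Big\{y_k^T(e_k-e_{k+1})-\frac{t_k}2|y_k|^2-\frac{w_k}2e_k^TAe_k\Big\},$$
in which the weights are held fixed under variations. Eliminating $y_k$ leaves a kinetic term $|e_{k+1}-e_k|^2/2t_k$ minus a potential term $w_kf_k/2$.

**Proposition 3.1.** *Define $\varphi_k$ and $d_k$ by*
$$y_k=y_{k-1}+w_kr_k+\varphi_k,\qquad r_{k+1}=r_k-t_kAy_k+d_k.\tag{2}$$
*Then (2) is the discrete Lagrange-d'Alembert system $\partial\mathcal S/\partial e_k=\varphi_k$, $\partial\mathcal S/\partial y_k=-A^{-1}d_k$. In the absence of rounding errors, $\varphi_k=d_k=0$.*

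*Proof*: The two derivatives are $y_k-y_{k-1}-w_kr_k$ and $e_k-e_{k+1}-t_ky_k$. In exact arithmetic, dividing the update of $p_k$ by $\rho_k$ gives $\varphi_k=0$. Also $\alpha_kp_k=t_ky_k$, which gives $d_k=0$. $\square$

Without the forces, (2) reads
$$e_{k+1}-e_k=\frac{t_k}{t_{k-1}}(e_k-e_{k-1})-t_kw_kAe_k .$$
The variation of the weights thus plays the part of a dissipation term linear in the velocity. Forced discrete systems of this kind are treated in [19].

### 3.2 Conserved Quantities in the Absence of Rounding Errors

A *state* is a pair $(r,y)$ labeled either incoming ($\iota=1$) or outgoing ($\iota=-1$). The unforced motion alternates two maps.

- The *kick* takes an incoming state $(r,y)$ to the outgoing state $(r,y+wr)$, where $w=1/|r|^2$.
- The *drift* takes an outgoing state $(r,y)$ to the incoming state $(r-tAy,y)$, where $t=1/(y^TAy)$.

For $z>0$ outside $[1,\kappa]$, let $R=(A-zI)^{-1}$. Assign to each state the numbers
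$$a=r^TRr,\qquad g=r^TARy+\frac\iota2,\qquad c=z\,y^TARy,$$
$$\Delta=g^2-ac,\qquad\omega=r^Ty+\frac{\iota-1}2 .$$

**Lemma 3.1.** *The kick and the drift act by*
$$
\begin{aligned}
\text{kick:}\quad&(a,g,c)\mapsto(a,\ g+zwa,\ c+2zwg+z^2w^2a),\\
\text{drift:}\quad&(a,g,c)\mapsto(a-2tg+t^2c,\ g-tc,\ c).
\end{aligned}\tag{3}
$$
*Both maps conserve $\Delta$ and $\omega$.*

*Proof*: Since $AR=I+zR$,
$$r^TARr=1/w+za,\qquad y^TA^2Ry=1/t+c .$$
In a kick, $r^TARy$ increases by $1+zwa$ while $\iota/2$ decreases by $1$. The change in $c$ is $2zw(g-\frac12)+zw^2(1/w+za)$.

In a drift, $r^TARy$ decreases by $1+tc$ while $\iota/2$ increases by $1$. The change in $a$ is $-2t(g+\frac12)+t^2(1/t+c)$.

This proves (3), and conservation of $\Delta$ follows by expansion. Finally, $r^Ty$ increases by $1$ in a kick and decreases by $1$ in a drift, so $\omega$ is conserved. $\square$

No orthogonality between vectors is assumed in this lemma. It will be used with
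$$z_-=1-s,\qquad z_+=\frac{\kappa}{1-s},\qquad 0<s\le\tfrac12 .$$
Associate with these two values the norms
$$\nu_-(r)=\|r\|_{A^{-1}},\quad\mu_-(y)=|y|,\qquad\nu_+(r)=|r|/\sqrt\kappa,\quad\mu_+(y)=\|y\|_A .$$
For $z=z_-$, the eigenvalues of $AR$ lie in $[1,1/s]$. For $z=z_+$, the eigenvalues of $-zR$ lie in $[1,1/s]$. Consequently $a,c\ge0$ for $z_-$ and $a,c\le0$ for $z_+$. In both cases,
$$\|AR\|\le\frac1s,\qquad\frac{\nu_\pm(r)^2}2\le|a|\le\frac{\nu_\pm(r)^2}s,\qquad\frac{\mu_\pm(y)^2}2\le|c|\le\frac{\mu_\pm(y)^2}s.\tag{4}$$

**Lemma 3.2.** *Let $z=z_\pm$, and consider a state with $|\omega|\le\frac14$. Then $|g|\le1+\sqrt{ac}$. If also $\Delta>0$, then $\sqrt{ac}\le2/s$; moreover, $g>0$ for $z_-$, and $g$ has the sign of $\iota$ for $z_+$.*

*Proof*: For $z_-$, put $g_0=\frac12+\omega$, so that $g-g_0=z\,r^TRy$. The Cauchy-Schwarz inequality and $0\prec R\preceq AR$ give $(g-g_0)^2\le z\,ac$.

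For $z_+$, put $g_0=\iota/2$, so that $g-g_0=r^TARy$. The Cauchy-Schwarz inequality and $0\prec-AR\preceq-\kappa R$ give $(g-g_0)^2\le(\kappa/z)\,ac$.

In both cases $0<|g_0|\le1$ and
$$|g-g_0|\le\sqrt{1-s}\,\sqrt{ac},$$
which proves the first claim. If $\Delta>0$, then $|g|>\sqrt{ac}\ge|g-g_0|$, so $g$ has the sign of $g_0$. Furthermore, $\sqrt{ac}\le1+\sqrt{1-s}\sqrt{ac}$, and $1-\sqrt{1-s}\ge s/2$. $\square$

## 4 STABILITY AND CONVERGENCE IN THE PRESENCE OF ROUNDING ERRORS

### 4.1 Effect of the Forces in One Step

Let $\hat y_k=y_{k-1}+w_kr_k$. By (2), step $k$ passes through the states
$$S_k^0=(r_k,y_{k-1}),\quad S_k^1=(r_k,\hat y_k),\quad S_k^2=(r_k,y_k),\quad S_k^3=(r_k-t_kAy_k,\ y_k).$$
Here $S_k^0$ and $S_k^3$ are incoming, and the other two are outgoing. The transition $S_k^0\to S_k^1$ is an exact kick, and $S_k^2\to S_k^3$ is an exact drift. The two *forced transitions* are $S_k^1\to S_k^2$, caused by $\varphi_k$, and $S_k^3\to S_{k+1}^0$, caused by $d_k$. The change of a quantity $X$ in a forced transition is denoted by $[X]$.

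All errors of step $k$ will be measured by
$$\eta_k=\varepsilon\kappa\,t_k|y_k|^2,\qquad\text{which satisfies}\quad\varepsilon\le\eta_k\le\varepsilon\kappa .$$

**Lemma 4.1.** *Let $\varepsilon\kappa$ be below a sufficiently small absolute constant. Suppose that the steps before $k$ are defined and $r_k\neq0$. Suppose also that $S_k^0$ has $|\omega|\le\frac18$, and has $\Delta>0$ for both $z=\frac12$ and $z=2\kappa$. Then step $k$ is defined, and the following hold.*

*(i) $f_k|y_k|^2\le C$ and $|r_k|^2\le C\kappa t_k$.*

*(ii) There are a scalar $\chi_k$ and a vector $\psi_k$ with $|\chi_k|+|\psi_k||y_k|\le C\eta_k$ such that*
$$\alpha_kp_k=(1+\chi_k)t_ky_k,\qquad d_k=-\chi_kt_kAy_k+\psi_k .$$

*(iii) $f_k-f_{k+1}=t_k\big(1+2\omega(S_k^0)+O(\varepsilon\kappa)\big)$.*

*(iv) For every $s\in(0,\frac12]$ and $z=z_\pm$, each of the two forced transitions satisfies*
$$|[\omega]|\le C\eta_k,\qquad|[g]|\le\frac{C\eta_k}s,\qquad|[c]|\le\frac{C\eta_k}s|c|,\qquad|[\Delta]|\le\frac{C\eta_k}{s^2}.$$

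*Proof*: The index $k$ is omitted where possible. Write $\omega_0=\omega(S_k^0)=r^Ty_{k-1}$.

**The force $\varphi$ and claim (i).** By Lemma 3.1, the hypotheses on $\omega$ and $\Delta$ also hold at $S_k^1$. Lemma 3.2 and (4), with $s=\frac12$, give
$$\nu_\pm(r)\,\mu_\pm(\hat y)\le8 .$$
Divide the computed update of $p_k$ by $\rho_k$. Assumption 2.1(b)-(d) then gives $|\varphi|\le C\varepsilon(|y_{k-1}|+1/|r|)$. Since $|\hat y|^2=|y_{k-1}|^2+(1+2\omega_0)/|r|^2$, it follows that $\hat y\ne0$ and
$$|\varphi|\le C\varepsilon|\hat y| .$$
Hence $\mu_\pm(\varphi)\le C\varepsilon\sqrt\kappa\,\mu_\pm(\hat y)$, so $\mu_\pm(y)$ and $\mu_\pm(\hat y)$ agree within a factor of $2$. Therefore
$$\nu_\pm(r)\,\mu_\pm(y)\le16,\tag{5}$$
which is (i).

Next, $|r|\le\sqrt{\kappa f}$ gives $|r||\varphi|\le C\varepsilon\sqrt\kappa$. Thus $r^Ty=1+\omega_0+r^T\varphi\ge\frac12$, and so $2|r||y|\ge1$. By (i),
$$|r|\le2|r|^2|y|\le C\kappa t|y|.\tag{6}$$
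This yields the first of the two bounds
$$|r||\varphi|\le C\eta,\qquad\mu_\pm(\varphi)\le C\eta\,\mu_\pm(y).\tag{7}$$
For $\mu_-$, the second bound follows from $\varepsilon\le\eta$. For $\mu_+$, it follows from
$$\varepsilon\sqrt\kappa\,|y|=\varepsilon\,(\kappa t|y|^2)^{1/2}\|y\|_A\le\eta\|y\|_A ,$$
because $\kappa t|y|^2\ge1$.

**The force $d$ and claim (ii).** Assumption 2.1(a),(b) gives
$$|\sigma-p^TAp|\le3\varepsilon\kappa|p|^2=3\eta\,p^TAp .$$
Hence $\sigma>0$, and step $k$ is defined. Since $t=\rho^2/(p^TAp)$, one obtains $\alpha p=(1+\chi)ty$ with $|\chi|\le C\eta$.

Put $\psi=r_{k+1}-r+\alpha Ap$, so that $d=-\chi tAy+\psi$. Assumption 2.1(a),(d) and (6) give
$$|\psi|\le C\varepsilon(\kappa\alpha|p|+|r|)\le C\varepsilon\kappa t|y|=C\eta/|y| .\tag{8}$$

**The energy balance (iii).** By (7), $r^Ty=1+\omega_0+O(\eta)$. Therefore
$$
\begin{aligned}
\|r-(1+\chi)tAy\|_{A^{-1}}^2&=f-2(1+\chi)t\,r^Ty+(1+\chi)^2t\\
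&=f-t\big(1+2\omega_0+O(\eta)\big)\le f .
\end{aligned}
$$
Adding $\psi$ to the vector changes its squared norm by at most $|\psi|(2\sqrt f+|\psi|)$. By (i) and (8), this is at most $C\varepsilon\kappa t|y|\cdot C/|y|=C\varepsilon\kappa t$.

**Claim (iv) for $S_k^1\to S_k^2$.** Here $a$ is unchanged, $[\omega]=r^T\varphi$, and $[g]=r^TAR\varphi$. The bounds on $[\omega]$ and $[g]$ follow from (4) and (7). The same estimates give
$$|[c]|\le s^{-1}\mu_\pm(\varphi)\big(2\mu_\pm(\hat y)+\mu_\pm(\varphi)\big)\le C\eta\,\mu_\pm(\hat y)^2/s\le C\eta|c|/s .$$
By (4) and (5), $|a|\,|[c]|\le C\eta/s^2$. Lemma 3.2 and (4) give $|g|\le C/s$ at $S_k^1$, so $|[g^2]|\le C\eta/s^2$. This bounds $[\Delta]$.

**Claim (iv) for $S_k^3\to S_{k+1}^0$.** Here $c$ is unchanged, and
$$[\omega]=-\chi+\psi^Ty,\qquad[g]=-\chi t\,y^TA^2Ry+\psi^TARy .$$
Since $t|y^TA^2Ry|\le1/s$, the bounds on $[\omega]$ and $[g]$ follow from (ii).

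For both signs, the definitions of the norms give
$$\nu_\pm(tAy)\,\mu_\pm(y)\le1,\qquad\nu_\pm(\psi)\,\mu_\pm(y)\le|\psi||y| .$$
Put $r'=r-tAy$. It follows that $\nu_\pm(r')\mu_\pm(y)\le17$ and $\nu_\pm(d)\mu_\pm(y)\le C\eta$. By (4),
$$|[a]|\,|c|\le s^{-2}\,\nu_\pm(d)\big(2\nu_\pm(r')+\nu_\pm(d)\big)\,\mu_\pm(y)^2\le C\eta/s^2 .$$
At $S_k^3$ one has $|\omega|\le\frac18+C\eta\le\frac14$. Lemma 3.2 and (4) therefore give $|g|\le C/s$ there, and again $|[g^2]|\le C\eta/s^2$. $\square$

### 4.2 Accumulated Effect of the Forces

Fix $\tau\in(0,\frac12]$, and define
$$\delta=\varepsilon\kappa\log(1/\tau),\qquad N=\min\{k:\ f_k\le\tau^2f_0\}.\tag{9}$$
Note that $\varepsilon\kappa\le\delta/\log2$.

**Lemma 4.2.** *If $\delta$ is below a sufficiently small absolute constant, then $N$ is finite, and the hypotheses of Lemma 4.1 hold for all $k<N$. Moreover,*
$$\sum_{k<N}\eta_k\le C\delta,\qquad f_k-f_{k+1}=\big(1+O(\delta)\big)t_k\quad(k<N).\tag{10}$$

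*Proof*: The initial state $S_0^0=(b,0)$ has $\omega=0$, and has $\Delta=\frac14$ for every $z$. Suppose that, for all $j\le k$, the hypotheses of Lemma 4.1 hold and $f_j>\tau^2f_0$. By (iii), $f_j-f_{j+1}\ge t_j/2$. By (i),
$$\eta_j\le C\varepsilon\kappa\,\frac{t_j}{f_j}\le C\varepsilon\kappa\Big(1-\frac{f_{j+1}}{f_j}\Big).\tag{11}$$
The last factor is at most $\log(f_j/f_{j+1})$ for $j<k$, and at most $1$ for $j=k$. Hence
$$\sum_{j\le k}\eta_j\le C\varepsilon\kappa\big(1+2\log(1/\tau)\big)\le C\delta,$$
with a constant independent of $k$.

Apply Lemma 3.1, and Lemma 4.1(iv) with $s=\frac12$. They show that $S_{k+1}^0$ has $|\omega|\le C\delta$, and has $|\Delta-\frac14|\le C\delta$ for $z=\frac12$ and $z=2\kappa$. For small $\delta$, the hypotheses therefore hold at $k+1$, unless $f_{k+1}\le\tau^2f_0$. This completes the induction.

By (i), $t_k\ge|r_k|^2/(C\kappa)\ge f_k/(C\kappa)$. Thus $f_k$ decreases geometrically, and $N$ is finite. The second statement in (10) follows from (iii) and $|\omega|\le C\delta$. $\square$

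### 4.3 Spectrum of the Associated Mass-Spring Chain

Replace $A$ by a scalar $z$ in the action sum, and eliminate the momenta. The result is $\frac12(\mathcal K-z\mathcal M)$, where
$$\mathcal K(\xi)=\sum_{k<N}\frac{(\xi_{k+1}-\xi_k)^2}{t_k},\qquad\mathcal M(\xi)=\sum_{k<N}w_k\xi_k^2 ,$$
for $\xi=(\xi_0,\dots,\xi_{N-1})\in\mathbb R^N$ and $\xi_N=0$. These are the stiffness and mass forms of a chain of springs. The conserved quantities locate its spectrum.

**Proposition 4.1.** *If $\delta$ is below a sufficiently small absolute constant, then for all $\xi$,*
$$(1-C\sqrt\delta)\,\mathcal M(\xi)\le\mathcal K(\xi)\le(1+C\sqrt\delta)\,\kappa\,\mathcal M(\xi).$$

*Proof*: By (10) and Lemma 4.1(iv), the total change of $\Delta$ is at most $C\delta/s^2$. Choose $s=C_1\sqrt\delta$, with an absolute constant $C_1$ for which this is at most $\frac18$. For small $\delta$, one has $s\le\frac12$.

Fix $z=z_-$ or $z=z_+$. Every state from $S_0^0$ to $S_N^0$ then has $\Delta\ge\frac18$ and $|\omega|\le\frac14$. Since $ac\ge0$, it also has $g^2\ge\frac18$.

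Let $h_k^{(i)}$ be the value of $h=c/g$ at $S_k^i$. Then $h_0^{(0)}=0$. In all later states $y\ne0$, so $h\ne0$. Lemma 3.2 determines the signs. For $z_-$, $h$ is positive. For $z_+$, it is negative in incoming states and positive in outgoing states.

For the kick, (3) gives
$$h_k^{(1)}-h_k^{(0)}-zw_k=\frac{zw_k\,\Delta(S_k^0)}{g(S_k^0)\,g(S_k^1)}.\tag{12}$$
The right side is positive for $z_-$ and negative for $z_+$.

For the drift, (3) gives $1/h_k^{(3)}=1/h_k^{(2)}-t_k$. Put $\Theta_k=h_k^{(2)}/h_k^{(3)}=1-t_kh_k^{(2)}$. Expansion verifies that
$$\frac{(\xi_{k+1}-\xi_k)^2}{t_k}-h_k^{(2)}\xi_k^2+h_k^{(3)}\xi_{k+1}^2=\frac{(\Theta_k\xi_k-\xi_{k+1})^2}{t_k\Theta_k}.\tag{13}$$
The right side is nonnegative for $z_-$ and nonpositive for $z_+$.

By Lemma 4.1(iv) and $g^2\ge\frac18$, each forced transition multiplies $h$ by a positive factor $\exp(O(\eta_k/s))$. Define positive numbers $m_k$ and $m_k'$ by
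$$m_0=1,\qquad m_k'h_k^{(2)}=m_kh_k^{(1)},\qquad m_{k+1}h_{k+1}^{(0)}=m_k'h_k^{(3)} .$$
By (10), all of them equal $\exp(O(\delta/s))=1+O(\sqrt\delta)$.

Multiply (13) by $m_k'$, sum over $k<N$, and use $h_0^{(0)}=0$ and $\xi_N=0$. For $z_-$, this and (12) give
$$\sum_{k<N}m_k'\frac{(\xi_{k+1}-\xi_k)^2}{t_k}\ \ge\ \sum_{k<N}m_k\big(h_k^{(1)}-h_k^{(0)}\big)\xi_k^2\ \ge\ z_-\sum_{k<N}m_kw_k\xi_k^2 .$$
For $z_+$, both inequalities are reversed. Since $z_-=1-O(\sqrt\delta)$ and $z_+=(1+O(\sqrt\delta))\kappa$, the result follows. $\square$

### 4.4 Rate of Convergence

**Theorem 4.1.** *There are absolute constants $c_0,C>0$ with the following property. Let Assumption 2.1 hold, let $0<\tau\le\frac12$, and suppose that*
$$\delta=\varepsilon\kappa\log(1/\tau)\le c_0 .$$
*Put $\kappa'=(1+C\sqrt\delta)\kappa$. Then CG reaches, without breakdown, a first index $N$ at which $\|r_N\|_{A^{-1}}\le\tau\|b\|_{A^{-1}}$. The norms $\|r_k\|_{A^{-1}}$ decrease strictly up to this index, and*
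$$\|r_k\|_{A^{-1}}\le3\left(\frac{\sqrt{\kappa'}-1}{\sqrt{\kappa'}+1}\right)^{k}\|b\|_{A^{-1}}\qquad(k<N),\tag{14}$$
$$N\le1+\tfrac12\sqrt{\kappa'}\,\log(3/\tau),\tag{15}$$
$$\|x_*-x_k\|_A\le\|r_k\|_{A^{-1}}+C\delta\,\|x_*\|_A\qquad(k\le N).\tag{16}$$

*Proof*: Apply Lemma 4.2 and Proposition 4.1 with $\tau/2$ in place of $\tau$, which at most doubles $\delta$. Let $N'\ge N$ be the corresponding index in (9). If the computation was stopped at $N$, continue it in exact arithmetic for this purpose. Absence of breakdown and monotonicity follow from Lemma 4.2.

Identify $\mathcal K$ and $\mathcal M$ with their $N'\times N'$ matrices, and put $J=\mathcal M^{-1}\mathcal K$. The matrix $J$ is tridiagonal and self-adjoint in the inner product defined by $\mathcal K$. By Proposition 4.1, its spectrum lies in a positive interval whose endpoints have ratio at most $\kappa'$.

Put $q=(\sqrt{\kappa'}-1)/(\sqrt{\kappa'}+1)$. The shifted Chebyshev polynomial $P$ of degree $k$, normalized by $P(0)=1$, satisfies $|P|\le2q^k$ on this interval.

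Define $\xi^*_j=\sum_{i=j}^{N'-1}t_i$. The matrix $\mathcal K$ maps $\xi^*$ to $(1,0,\dots,0)^T$. Hence, for $i\ge1$, the vector $J^i\xi^*$ vanishes at all indices $\ge i$. It follows that $P(J)\xi^*$ agrees with $\xi^*$ at all indices $\ge k$. Therefore
$$\sum_{i=k}^{N'-1}t_i\le\mathcal K\big(P(J)\xi^*\big)\le4q^{2k}\,\mathcal K(\xi^*)=4q^{2k}\sum_{i=0}^{N'-1}t_i .$$
By the energy balance in (10),
$$f_k-f_{N'}\le4(1+C\delta)\,q^{2k}f_0 .$$
For $k<N$, one has $f_{N'}\le\tau^2f_0/4<f_k/4$. Thus
$$f_k\le\tfrac{16}3(1+C\delta)\,q^{2k}f_0\le9q^{2k}f_0,$$
which is (14). Taking $k=N-1$ and using $\log(1/q)\ge2/\sqrt{\kappa'}$ gives (15).

It remains to compare $r_k$ with the true error. Let $\zeta_k$ be the rounding error in the update of $x_k$, and put $\Gamma_k=x_*-x_k-A^{-1}r_k$. Then $\Gamma_0=0$ and
$$\Gamma_{k+1}=\Gamma_k-\zeta_k-A^{-1}\psi_k .$$
By Lemma 4.1(i) and (10),
$$\sum_{k<N}t_k|y_k|\le C\sum_{k<N}\frac{f_k-f_{k+1}}{\sqrt{f_k}}\le C\sqrt{f_0}.\tag{17}$$
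Also $N\varepsilon\le\sum_{k<N}\eta_k\le C\delta$. Assumption 2.1(d) gives $|x_{k+1}|\le(1+\varepsilon)(|x_k|+\alpha_k|p_k|)$, and $\alpha_k|p_k|\le2t_k|y_k|$. Hence $|x_k|\le C\sqrt{f_0}$ for $k\le N$, and
$$\|\zeta_k\|_A\le\sqrt\kappa\,|\zeta_k|\le C\varepsilon\sqrt{\kappa f_0}.$$
Moreover, $\|A^{-1}\psi_k\|_A\le|\psi_k|$. Summing with (8), (15) and (17) gives, for $k\le N$,
$$\|\Gamma_k\|_A\le C\varepsilon\,(N\sqrt\kappa+\kappa)\sqrt{f_0}\le C\delta\sqrt{f_0}.$$
Since $\sqrt{f_0}=\|x_*\|_A$, this proves (16). $\square$

Two choices of the tolerance are of particular interest. Taking $\tau=\varepsilon\kappa$ shows that smallness of $\varepsilon\kappa$ alone suffices. In that case CG attains relative error $O\big(\varepsilon\kappa\log\frac1{\varepsilon\kappa}\big)$ in $O\big(\sqrt\kappa\log\frac1{\varepsilon\kappa}\big)$ steps.

Taking $\tau=u/\sqrt\kappa$ shows that the updated residual satisfies $|r_N|\le u|b|$ after $O(\sqrt\kappa\log(\sqrt\kappa/u))$ steps, provided $\varepsilon\kappa\log(\sqrt\kappa/u)\le c_0$. This gives a sufficient condition for the behavior assumed in [10].

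### 4.5 Preconditioned Iteration

Let $M$ be a positive definite preconditioner. Preconditioned CG computes $\tilde r_k\approx M^{-1}r_k$. It replaces the formulas for $\rho_k$ and $p_k$ in (1) by $\rho_k=r_k^T\tilde r_k$ and $p_k=\tilde r_k+\beta_kp_{k-1}$.

**Proposition 4.2.** *Let the operations satisfy Assumption 2.1, and suppose that*
$$\|\tilde r_k-M^{-1}r_k\|_M\le\varepsilon_M\|r_k\|_{M^{-1}},\qquad\varepsilon_M\le1 .$$
*Then Theorem 4.1 holds for preconditioned CG, with $\kappa$ replaced by the condition number of $\hat A=M^{-1/2}AM^{-1/2}$, and $\varepsilon$ replaced by $C(\varepsilon\kappa(M)+\varepsilon_M)$.*

*Proof*: Multiply $x_k,p_k,\tilde r_k$ by $M^{1/2}$, and $b,r_k,v_k$ by $M^{-1/2}$. This turns the iteration into (1) for $\hat A$, and preserves the norms in (14) and (16).

The bounds (b) and (d) increase by a factor of at most $\kappa(M)^{1/2}$. The bound (a) increases by a factor of at most $\kappa(M)$, because $\|A\|\le\|M\|\|\hat A\|$. In the new variables, $|\tilde r_k-r_k|\le\varepsilon_M|r_k|$. This error is absorbed into the bound (b) for $\rho_k$ and the bound (d) for $p_k$. $\square$

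## 5 NECESSITY OF THE PRECISION CONDITION

The factor $\log(1/\tau)$ in Theorem 4.1 arose from summing (11). The following example shows that neither this factor nor the factor $\kappa$ can be removed.

**Theorem 5.1.** *For every $\kappa>1$ and $u\in(0,1)$, there is a positive definite $3\times3$ system with condition number $\kappa$, and a choice of rounding errors allowed by the standard model, such that*
$$\frac{\|r_k\|_{A^{-1}}}{\|b\|_{A^{-1}}}\ge k\exp\Big(-\frac7{u(\kappa-1)}\Big)\qquad\text{for all }k\ge1 .$$
*In particular, if $u(\kappa-1)\log(1/\tau)>7$, then the tolerance $\tau$ is never reached.*

*Proof*: Let $\mathbf 1=(1,1,1)^T$, and put
$$A=I+\tfrac{\kappa-1}3\mathbf 1\mathbf 1^T,\qquad\theta=\tfrac13u(\kappa-1).$$
The matrix $A$ has condition number $\kappa$, and acts as the identity on the plane $\Pi=\mathbf 1^\perp$. Take any nonzero $b\in\Pi$.

Let all operations be exact, except the nine multiplications in each product $Ap$. The error in row $i$ can then be any number of modulus at most $u\sum_jA_{ij}|(p)_j|$, and this bound is at least $\theta|p|$. Thus any error vector of norm $\theta|p|$ can occur.

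Suppose that $r_k,p_k\in\Pi$ are nonzero and $r_k^Tp_k=|r_k|^2$, as is the case for $k=0$. Let $\vartheta_k$ be the angle between them, so that $\cos\vartheta_k=|r_k|/|p_k|$ and $\vartheta_0=0$. Choose a unit vector $o_k\in\Pi$ orthogonal to $p_k$, with $o_k^Tr_k\le0$. Choose the rounding errors so that
$$v_k=p_k+\theta|p_k|\,o_k .$$
Then $\alpha_k=|r_k|^2/|p_k|^2$, and $r_k-\alpha_kp_k=-|r_k|\sin\vartheta_k\,o_k$. Therefore
$$r_{k+1}=-|r_k|\,(\sin\vartheta_k+\theta\cos\vartheta_k)\,o_k .$$
This vector is nonzero and orthogonal to $p_k$, so the hypotheses hold at $k+1$. Moreover,
$$\tan\vartheta_{k+1}=\frac{\beta_{k+1}|p_k|}{|r_{k+1}|}=\frac{|r_{k+1}||p_k|}{|r_k|^2}=\tan\vartheta_k+\theta .$$
Hence $\tan\vartheta_k=k\theta$, and
$$\frac{|r_k|^2}{|b|^2}=\prod_{j=0}^{k-1}\frac{(j+1)^2\theta^2}{1+j^2\theta^2}=k^2\theta^2\prod_{j=1}^{k-1}\Big(1+\frac1{j^2\theta^2}\Big)^{-1}.$$
Euler's product formula gives
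$$\prod_{j\ge1}\Big(1+\frac1{j^2\theta^2}\Big)=\frac{\sinh(\pi/\theta)}{\pi/\theta}\le\theta e^{\pi/\theta}.$$
Since $\theta\ge e^{-1/\theta}$, it follows that $|r_k|^2\ge k^2e^{-(\pi+1)/\theta}|b|^2$. Finally, $3(\pi+1)/2<7$, and the $A^{-1}$-norm equals the Euclidean norm on $\Pi$. $\square$

For this system, Assumption 2.1 holds with $\varepsilon=O(u)$. For $\kappa\ge2$, Theorems 4.1 and 5.1 therefore match up to an absolute constant. The example concerns errors permitted by the standard model. It is not claimed that round-to-nearest arithmetic produces this particular sequence of errors.

## 6 CONCLUSION

The worst-case precision requirement of the conjugate gradient method has been determined up to a constant factor. When $\varepsilon\kappa\log(1/\tau)$ is small, the method obeys the Chebyshev bound with an almost unchanged condition number. When this quantity is large, the tolerance may never be reached. The analysis writes the iteration as a forced discrete mechanical system, and bounds the effect of the forces on its conserved quantities by the relative energy dissipated.

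## 7 IDEAS FOR FUTURE WORK

- **Bounds that depend on the eigenvalue distribution**: Only the spectral interval is used here. The quantity $\Delta$ is also conserved for $z$ in interior spectral gaps, which may lead to bounds for clustered spectra under the same precision condition.
- **Explicit constants**: The constants $c_0$ and $C$ have not been evaluated, and the loss $O(\sqrt\delta)$ in $\kappa'$ is not claimed to be optimal.
- **Other implementations**: Pipelined and $s$-step variants of CG produce different forces in (2), and are not covered by Theorem 4.1.
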